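\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmintro}{Theorem}

\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\Q{\mathbb Q}
\def\K{\mathbb K}\def\D{\mathbb D}
\def\Hil{\mathcal H}\def\Pol{\mathcal P}\def\Exc{\mathcal E}
\def\Sb{\overline\Sigma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Global Bohr-Sommerfeld conditions for non-self-adjoint Toeplitz operators: polynomial symbols on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the semiclassical spectrum of a Toeplitz operator on the two-sphere whose symbol is a generic complex polynomial of any degree. The operator need not be close to a self-adjoint one. Its eigenvalues have a limit distribution, which is carried by analytic curves, and on these curves they obey complex Bohr-Sommerfeld conditions with exponentially small error. The proof rests on a WKB theorem for differential equations of arbitrary order: to any prescribed exponential accuracy, the monodromy is given by integer Laurent polynomials in the Voros symbols. As an example, we consider the Lipkin-Meshkov-Glick model in a complex field.
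\end{abstract}

\section{Introduction}

Let $M=\mathbb S^2\simeq\C P^1$, with prequantum line bundle $L=\mathcal O(1)$, and let $\Pi_k$ be the orthogonal projector onto $\Hil_k=H^0(M,L^k)$. A function $f:M\to\C$ defines the Toeplitz operators $T_k(f)=\Pi_kf$ on $\Hil_k$, which are matrices of size $k+1$. We are interested in their eigenvalues as $k\to+\infty$.

For real $f$, these are given by Bohr-Sommerfeld conditions, proved by Charles \cite{Cha} at regular values and by Le Floch \cite{LF1,LF2} at elliptic and hyperbolic critical values. Much less is known for complex $f$. Approximate eigenvalues typically fill a two-dimensional region \cite{BU}, and after a tiny random perturbation the eigenvalues follow the Weyl law, that is, the image of the area measure by $f$ \cite{Olt}. Yet for unperturbed matrices of this kind, computations show eigenvalues lying on curves (see for instance \cite{TC}), and it is natural to attribute this to quantization conditions on complex cycles.

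Such conditions have been proved for analytic symbols with small imaginary part, by Rouby \cite{Rou} and by Deleporte and Le Floch \cite{DLF}, and near an elliptic critical value by R\'eguer \cite{Reg}. In these works the relevant cycle stays close to the real phase space. Global results are available when the problem reduces to a differential equation of order two, where Stokes graphs can be used \cite{Fed,STT}. In this article we treat generic polynomial symbols of every degree, in the whole complex plane of energies.

\subsection{Main theorem}

Let $\Pol_d$ be the space of restrictions to $\mathbb S^2$ of complex polynomials of degree at most $d$ in $x_1,x_2,x_3$. For $f\in\Pol_d$, let $\Sigma_E$ be the curve $\{f=E\}$ in the complex quadric $\{x_1^2+x_2^2+x_3^2=1\}$. The connection of $L$ extends to this quadric, and we write $\exp(Z_\gamma(E))$ for its holonomy along $\gamma\in H_1(\Sigma_E,\Z)$. Counting multiplicities, set
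\[ \mu_k=\frac1{k+1}\sum_{\lambda\in\operatorname{Sp}T_k(f)}\delta_\lambda . \]

\begin{thmintro}[Theorem \ref{thm:main}, Propositions \ref{prop:generic} and \ref{prop:atoms}]
Let $d\ge2$. For Lebesgue almost every $f\in\Pol_d$, there is a finite set $\Exc\subset\C$ such that the following holds.
\begin{enumerate}
\item The measures $\mu_k$ converge weakly to a measure $\mu$ without atoms.
\item In $\C\setminus\Exc$, the support $\Gamma$ of $\mu$ is a locally finite graph with real analytic edges. The eigenvalues in any compact subset of $\C\setminus\Exc$ are at distance $O(k^{-1})$ from $\Gamma$.
\item Near an interior point of an edge, there are a primitive class $\gamma$ and a polynomial $Q\in\Z[x]$ of degree $n\geq1$, with $Q(0)\ne0$, such that
\[ \Gamma=\{\Re Z_\gamma=0\},\qquad \mu=\frac n{2\pi}|dZ_\gamma| . \]
The eigenvalues near this point are, with multiplicities and up to $O(e^{-ck})$, the solutions of
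\begin{equation}\label{eq:BS} Q\big(X_\gamma(E,k)\big)=0 . \end{equation}
Here $c>0$, and $\log X_\gamma\sim kZ_\gamma+\sum_{\ell\ge0}k^{-\ell}Z_\gamma^{(\ell)}$ is holomorphic in $E$.
\end{enumerate}
\end{thmintro}

Thus all but $o(k)$ of the eigenvalues are governed by Bohr-Sommerfeld conditions. Since the Weyl measure of a generic $f$ is absolutely continuous, it is singular with respect to $\mu$.

The theorem has some limitations. We do not determine $Q$, nor which pieces of the curves $\{\Re Z_\gamma=0\}$ belong to $\Gamma$, and we do not exclude that edges accumulate at points of $\Exc$. Some genericity is needed in the first item, since $T_k((x_1+ix_2)^d)$ is nilpotent.

\subsection{Link with the usual conditions and with exact WKB analysis}

If $f$ is real and $\gamma$ is a real orbit, then $-iZ_\gamma$ is the principal action of \cite{Cha,LF1}, and the usual conditions have the form \eqref{eq:BS} with $Q(x)=x\pm1$.

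In general, the eigenvalue equation is a differential equation of order $d$, and $X_\gamma$ is a \emph{Voros symbol} \cite{Vor}: a resummation of the monodromy of a formal WKB solution. When $d\ge3$, crossings of Stokes curves create new Stokes curves \cite{BNR,HKT}, and the classical method breaks down. Gaiotto, Moore and Neitzke \cite{GMN} predicted that the true monodromy is still an integer combination of Voros symbols; see \cite{Sim,KNPS} for rigorous results on its growth. Our main tool is a version of this prediction.

\begin{thmintro}[Theorem \ref{thm:WKB}]
Assume \textup{(H1)} below and let $E_0$ be a regular value. There is a neighbourhood of $E_0$ on which, for every $N$, and for suitable choices of a basis and of the Voros symbols, the monodromy matrices of the equation $(T_k(f)-E)s=0$ around its singular points are, up to $O(e^{-Nk})$, Laurent polynomials in the $X_\gamma(E,k)$ with integer coefficients independent of $E$ and $k$.
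\end{thmintro}

The proof uses neither Borel summability nor a global Stokes graph. We glue exact local solutions and measure the exponential size of the gluing errors. A vanishing theorem in sheaf cohomology then shows that, at each exponential scale, these errors come from a change of the Voros symbols.

Several ingredients are borrowed. The gluing near a turning point is that of \cite{GMN}. Filtering solutions by their exponential size is the idea of \cite{KNPS} and of the sheaf quantizations of \cite{GT,Kuw}. Away from turning points, our vanishing argument is an elementary form of the microlocal Morse lemma \cite{KS}. Formal local systems like that of Lemma \ref{lm:exist} can also be built from spectral networks or Floer theory \cite{GMN,CN}; the point here is the comparison with the true solutions.

\subsection{Structure of the article}

Section 2 introduces the differential equation and the genericity assumptions. Section 3 contains the local models, whose construction is postponed to the appendix. We prove the vanishing theorem in section 4 and deduce the WKB theorem in section 5. The spectral results are obtained in section 6, and section 7 gives an explicit example.

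\section{Preliminaries and notations}

Throughout, $d\ge2$, $k$ is large and $h=k^{-1}$. The letters $c,C$ denote positive constants independent of $k$.

\subsection{Toeplitz operators as differential operators}

In a stereographic coordinate $z$, the elements of $\Pol_d$ are the functions
\[ f=\frac{F(z,\bar z)}{(1+|z|^2)^d},\qquad F(z,w)=\sum_{0\le i,j\le d}f_{ij}z^iw^j . \]
The space $\Hil_k$ consists of the polynomials of degree at most $k$, with the weight $(1+|z|^2)^{-k-2}$. View local sections of $L^k$ as homogeneous functions of degree $k$ of $(z_0,z_1)$, where $z=z_1/z_0$. Computing on monomials with the beta integral gives
\[ T_k(f)=\frac{(k+1)!}{(k+d+1)!}\sum f_{ij}\,\partial_{z_1}^j\partial_{z_0}^{d-j}z_1^iz_0^{d-i}. \]
Hence $P=T_k(f)-E$ is a differential operator acting on all local holomorphic sections of $L^k$. In the chart $z_0=1$,
\[ P=\sum_{j=0}^da_j(z,h)(h\partial_z)^j-E , \]
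where $a_j$ is polynomial in $z$ and holomorphic near $h=0$. The zeros of $a_d$ do not depend on $h$. The principal symbol of $T_k(f)$ is
\[ p(z,\xi)=\sum_j a_j(z,0)\xi^j=\sum f_{ij}z^i\xi^j(1-z\xi)^{d-j}. \]
It equals $F(z,w)/(1+zw)^d$ when $\xi=w/(1+zw)$. Everything is equivariant under rotations, so the point $z=\infty$ plays no special role.

\subsection{Complex energy curves}

The coefficient $a_d$ is a section of $\mathcal O(2d)$. We call its zeros the \emph{poles}, and we assume:
\begin{itemize}
\item[(H1)] there are $2d$ distinct poles $o_1,\dots,o_{2d}$, and none of the residues $\varrho_i=-a_{d-1}(o_i,0)/\partial_za_d(o_i,0)$ is real.
\end{itemize}
Near $o_i$, one root of $p(z,\xi)=E$ behaves like $\varrho_i/(z-o_i)$ and the others are finite. The point $o_i$ is a regular singularity of $P$, with exponents $0,\dots,d-2$ and $\nu_i=k\varrho_i+O(1)$. None of these data depends on $E$.

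The closure of $\Sigma_E$ in $\C P^1\times\C P^1$ is the curve $\Sb_E=\{F=E(1+zw)^d\}$, of bidegree $(d,d)$. The set $\Sb_E\setminus\Sigma_E$ consists of one point above each pole. Let $\pi(z,w)=z$.

We say that $E$ is \emph{regular} if $\Sb_E$ is smooth, every fibre of $\pi:\Sb_E\to M$ has at least $d-1$ points, and the fibres above the poles have $d$ points. Then $\Sb_E$ is connected, of genus $(d-1)^2$. The branch values of $\pi$ are the \emph{turning points}. The set of values which are not regular is denoted by $\Exc$.

For regular $E$ and $\gamma\in H_1(\Sigma_E,\Z)$, we have
\[ Z_\gamma(E)=\oint_\gamma\xi\,dz \pmod{2i\pi\Z},\qquad Z_\gamma'(E)=\oint_\gamma\frac{dz}{\partial_\xi p}. \]
In particular $\Re Z_\gamma$ is well defined and harmonic. Set
\[ \Lambda_E=\{\gamma\in H_1(\Sigma_E,\Z);\ \Re Z_\gamma(E)=0\}. \]

\subsection{Generic symbols}\label{sect:generic}

Our other two assumptions are the following.
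\begin{itemize}
\item[(H2)] The set $\Exc$ is finite.
\item[(H3)] For every regular $E$, the map $\gamma\mapsto Z'_\gamma(E)$ sends a basis of $\Lambda_E$ to an $\R$-linearly independent family. In particular, $\Lambda_E$ has rank at most $2$.
\end{itemize}

\begin{prop}\label{prop:generic}
Almost every $f\in\Pol_d$ satisfies \textup{(H1)}, \textup{(H2)} and \textup{(H3)}.
\end{prop}

\begin{proof}
The coefficient $a_d$ is an arbitrary section of $\mathcal O(2d)$. Adding an element of $\Pol_{d-1}$ to $f$ preserves $a_d$ and changes any given $\varrho_i$ arbitrarily. So (H1) holds almost everywhere.

For (H2), consider the sets of tuples $(f,z,w)$ or $(f,z,w,w')$ defined by the following conditions:
\begin{itemize}
\item[$I_1$:] the curve $\{F=0\}$ is singular at $(z,w)$;
\item[$I_2$:] $F(z,\cdot)$ vanishes on the divisor $3[w]$ (for $d\ge3$);
\item[$I_3$:] $F(z,\cdot)$ vanishes on $2[w]+[-1/z]$ (for $d\ge3$);
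\item[$I_4$:] $F(z,\cdot)$ vanishes on $2[w]+2[w']$ (for $d\ge4$).
\end{itemize}
Each $I_j$ is a vector bundle over a product of projective lines, of total dimension $\dim\Pol_d-1$. Its image in $\Pol_d$ is a proper algebraic subset. Under (H1), $E\in\Exc$ implies that $f-E$ lies in one of these images. So (H2) holds when $f$ lies in none of them.

Finally, the derivative of $Z_\gamma$ in the direction $g\in\Pol_{d-1}$ is $-\oint_\gamma g\,dz/\partial_\xi p$. The forms $g\,dz/\partial_\xi p$ are holomorphic on $\Sigma_E$, with at most simple poles at the $2d$ punctures. They span a space of dimension $d^2=(d-1)^2+2d-1$, so they exhaust all forms with these properties. Every class in $H^1(\Sigma_E,\R)$ is the real part of such a form. Hence, for independent classes $\gamma^1,\dots,\gamma^r$, the locally defined map $(f,E)\mapsto(\Re Z_{\gamma^j})_j$ is a submersion. By Sard's theorem, for almost every $f$, zero is a regular value of $E\mapsto(\Re Z_{\gamma^j})_j$. Only countably many families and charts are needed, and (H3) follows.
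\end{proof}

\section{Local models}

Until the end of section 5, we assume only (H1) and we fix a regular value $E_0$. The energy varies in a small disc $\D$ centred at $E_0$. We write $\Sigma=\Sigma_{E_0}$ and identify the groups $H_1(\Sigma_E,\Z)$ with $H=H_1(\Sigma,\Z)$. The loops $\gamma_1,\dots,\gamma_{2d}$ around the punctures generate the kernel of $H\to H_1(\Sb,\Z)$, with the single relation $\sum\gamma_i=0$.

\subsection{Formal and exact solutions}

Away from poles and turning points, each sheet $\xi(z,E)$ of $\Sigma_E$ carries a \emph{formal solution} $e^{kS}\sum_{\ell\ge0}k^{-\ell}b_\ell$ of $Ps=0$, with $\partial_zS=\xi$ and $b_0$ nowhere zero. It is unique up to a formal factor independent of $z$. A function $s$ is \emph{asymptotic} to it if $e^{-kS}s\sim\sum k^{-\ell}b_\ell$ locally uniformly in $(z,E)$. Set $\vartheta=e^{2i\pi/3}$. The following result is proved in the appendix.

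\begin{prop}\label{prop:local}
Near any point $o\in M$, and for $E$ near $E_0$, the equation $Ps=0$ has the following exact solutions, holomorphic in $E$.
\begin{enumerate}
\item For each sheet which is finite and unramified at $o$, a holomorphic solution asymptotic to a formal solution on this sheet.
\item If $o=o_i$, a solution on the punctured neighbourhood, with monodromy $e^{2i\pi\nu_i}$, asymptotic to a formal solution on the remaining sheet.
\item If $o$ is a turning point, three holomorphic solutions $y_n$, $n\in\Z/3\Z$, with $y_0+y_1+y_2=0$. There are a local coordinate $\zeta(z,E)$ and a holomorphic function $S^0(z,E)$ such that, for $|\arg(\vartheta^n\zeta)|<\pi$, the solution $y_n$ is asymptotic to a formal solution $W_n$ with phase $S^0-\frac23(\vartheta^n\zeta)^{3/2}$.
\end{enumerate}
\end{prop}

Near the \emph{Stokes ray} $\ell_n=\{\vartheta^n\zeta>0\}$, the solution $y_n$ is exponentially smaller than the other two, so $W_{n+1}=-W_{n+2}$ there. It follows that formal solutions have monodromy $-1$ around a ramification point of $\pi$.

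Let $\Sigma^\times$ be $\Sigma$ minus the ramification points. Choose a splitting of $H_1(\Sigma^\times,\Z)\to H$; the kernel of this map is freely generated by the loops around these points. Sending these loops to $-1$ defines a covering $\widetilde\Sigma\to\Sigma^\times$ with group $\{\pm1\}\times H$. A formal solution continues to a single-valued one on $\widetilde\Sigma$, which we fix and call $W$. The element $(\pm1,\gamma)$ multiplies $W$ by a formal factor
\[ \pm\exp\Big(kZ_\gamma+\sum_{\ell\ge0}k^{-\ell}Z^{(\ell)}_\gamma\Big). \]

Let $\K$ be the ring of sequences of holomorphic functions on $\D$ which are $O(e^{Ck})$ for some $C$; two sequences are identified if they agree for large $k$. A \emph{system of Voros symbols} is a homomorphism $X:H\to\K^\times$ such that
\[ \log X_\gamma\sim kZ_\gamma+\sum k^{-\ell}Z^{(\ell)}_\gamma \ \text{ uniformly on }\D,\qquad X_{\gamma_i}=e^{2i\pi\nu_i}. \]
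Such systems exist by Borel's lemma. Indeed, $\prod e^{2i\pi\nu_i}=1$, as one sees from the determinant of the monodromy of $P$. For $r=\sum n_\gamma[\gamma]$ in the group ring $\Z[H]$, we write $r(X)=\sum n_\gamma X_\gamma$.

\subsection{Models and frames}\label{sect:models}

Around each pole and each turning point of $\Sigma$, choose a disc $U$, round in the coordinate $z$ or $\zeta(\cdot,E_0)$ respectively. Let $B\subset U$ be the closed concentric disc of half radius. We take these discs disjoint, and so small that the phases $S_j$ of the sheets have the following properties.
\begin{itemize}
\item[(M1)] At a pole, if $S_d$ is the phase of the infinite sheet and $j\ne d$, the derivative of $\Re(S_d-S_j)$ along the circles centred at the pole does not vanish. This is possible because $\Im\varrho_i\neq0$.
\item[(M2)] At a turning point, for each pair of sheets other than the colliding pair, the derivative of $\Re(S_i-S_j)$ in some fixed direction of the $\zeta$-plane has a positive lower bound. The direction is the same for the two colliding sheets.
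\end{itemize}
In the disc of a turning point, let $\Omega_n$ be the closed sector between $\ell_n$ and $\ell_{n+1}$, widened by $\pi/6$ on both sides.

Complete these discs to a finite cover $(U_\alpha)$ of $M$ by small \emph{ordinary} discs. Their closures avoid the sets $B$, and each of them meets the disc of a turning point inside a single $\Omega_n$. We require that Proposition \ref{prop:local} hold near each $\overline U_\alpha$.

Let $R$ be either $\Z[H]$ or $\K$. In the second case, $[\gamma]$ stands for $X_\gamma$. We define a sheaf of $R$-modules $\mathcal M_\alpha$ on $U_\alpha$, the \emph{model}, as a direct sum of one \emph{block} for each component of $\pi^{-1}(U_\alpha)\subset\Sb$:
\begin{itemize}
\item for a finite unramified sheet, the constant sheaf $R$;
\item for the infinite sheet at $o_i$, the rank one local system with monodromy $[\gamma_i]$ on the punctured disc, extended by zero;
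\item for a ramified component, the \emph{Airy block}: the constant sheaf with generators $y_0,y_1,y_2$ and relation $y_0+y_1+y_2=0$.
\end{itemize}

We \emph{label} each generator by a lift of its sheet to $\widetilde\Sigma$. At a pole, the label is continued together with the generator. The label of $y_n$ is defined for $|\arg(\vartheta^n\zeta)|<\pi$, and the labels of $y_{n+1}$ and $y_{n+2}$ are opposite near $\ell_n$. Using one factor for each block, we normalize the solutions of Proposition \ref{prop:local} so that they are asymptotic to $W$ on these lifts. Over $\K$, the models are then identified with solutions of $Ps=0$, and we obtain an exact cocycle
\[ G_{\alpha\beta}:\mathcal M_\beta\to\mathcal M_\alpha \quad\text{on } U_\alpha\cap U_\beta . \]

A \emph{frame} is a local basis made of generators, where in the Airy block we use $(y_n,y_{n+1})$ on $\Omega_n$. Choose frames on each $U_\alpha\cap U_\beta$. Define $g^0_{\alpha\beta}:\mathcal M_\beta\to\mathcal M_\alpha$ over $\Z[H]$ by sending each frame vector $e$ to $\pm[\gamma]e'$, where $e'$ is the frame vector on the same sheet and $(\pm1,\gamma)$ carries the label of $e'$ to that of $e$.

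This is not quite a cocycle. On $\Omega_{n-1}\cap\Omega_n$, matching the two frames by their labels gives the \emph{Stokes matrix}
\begin{equation}\label{eq:stokes} y_n\mapsto y_n,\qquad y_{n+1}\mapsto-y_{n-1}=y_{n+1}+y_n . \end{equation}
This is the only defect. In particular, $\det g^0$ is an exact cocycle.

\subsection{Degrees}

For $r\in R$ and a bounded function $\theta:\D\to\R$, set
\[ \deg(r;\theta)=\begin{cases}\displaystyle\max_{n_\gamma\ne0}\ \sup_\D\,(\Re Z_\gamma+\theta)&\text{if } r=\sum n_\gamma[\gamma]\in\Z[H],\\[2mm]
\displaystyle\limsup_{k\to\infty}\ \sup_\D\,(k^{-1}\log|r_k|+\theta)&\text{if } r\in\K,\end{cases} \]
and $\deg r=\deg(r;0)$. In both rings,
\begin{gather*}
\deg(r+r';\theta)\le\max(\deg(r;\theta),\deg(r';\theta)),\\
\deg(rr';\theta+\theta')\le\deg(r;\theta)+\deg(r';\theta'),\qquad \deg([\gamma]r;\theta)=\deg(r;\theta+\Re Z_\gamma).
\end{gather*}
The evaluation $r\mapsto r(X)$ does not increase degrees.

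To follow the turning points as $E$ moves, choose diffeomorphisms $\kappa_E$ of $M$, smooth in $E$, with $\kappa_{E_0}=\mathrm{id}$. We require that $\kappa_E$ be the identity on the discs of the poles, and that $\zeta(\kappa_E(z),E)=\zeta(z,E_0)$ on those of the turning points.

If $W$ has phase $S$ on the label of a generator, the \emph{weight} $\varphi(z,E)$ of this generator is the logarithm of the norm of the section $e^S$ of $L$ at $\kappa_E(z)$. Let $b$ be a morphism between models, with matrix $(b_{ij})$ from a frame with weights $\varphi_j$ to a frame with weights $\varphi_i'$. Set
\[ \deg_zb=\max_{i,j}\deg\big(b_{ij};\varphi_i'(z,\cdot)-\varphi_j(z,\cdot)\big). \]
This is subadditive under composition. The off-diagonal part of \eqref{eq:stokes} has degree $-\frac43\Re(\vartheta^n\zeta)^{3/2}\le0$. Hence $\deg_zb$ does not depend on the frames, and it is continuous in $z$.

We write $b\equiv_Nb'$ if $\deg_z(b-b')<-N$ at every point. The maps $g^0_{\alpha\beta}$ and their inverses have degree $0$. There is $c_0>0$ such that the Stokes matrices are $\equiv_{c_0}1$ outside the discs $B$. So $g^0$ is a cocycle modulo $\equiv_{c_0}$.

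For a homomorphism $\eta$ from $H_1(\Sb,\Z)$ to an abelian group, let $D(\eta)_{\alpha\beta}$ be the diagonal matrix with entries $\eta(\gamma)$, where the $\pm[\gamma]$ are the entries of $g^0_{\alpha\beta}$. By construction, it is a cocycle for the cover of $\Sb$ by the components of the $\pi^{-1}(U_\alpha)$. Up to a universal sign, its cohomology class is $\eta$.

\begin{lm}\label{lm:first}
After decreasing $c_0$, one can choose $X$ and the normalization of the solutions so that $G\equiv_{c_0}g^0(X)$.
\end{lm}

\begin{proof}
Start with any $X$. Let $(\psi_j)$ and $(\psi_j')$ be bases of solutions, asymptotic to the same formal solutions near a point $z$, and write $\psi'_j=\sum_i c_{ij}\psi_i$. Cramer's rule for the Wronskian matrices gives
\[ c_{ij}=\big(\delta_{ij}+O(k^{-\infty})\big)e^{k(S_j-S_i)(z')} \]
for every $z'$ near $z$. If $i\ne j$, then $\Re(S_j-S_i)$ has no critical point, and a suitable choice of $z'$ gains a factor $e^{-ck}$ over $z'=\kappa_E(z)$. By compactness, $G\equiv_{c_0}e^{D}g^0(X)$, where $D$ is diagonal and $O(k^{-\infty})$.

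The entries of $D$ form a cocycle on $\Sb$, with values in the group of $O(k^{-\infty})$ sequences modulo those of degree $<-c_0$. Since $H_1(\Sb,\Z)$ is free, this cocycle is the sum of a coboundary and of some $D(\eta)$, with $\eta:H_1(\Sb,\Z)\to\K$ of size $O(k^{-\infty})$. We remove the coboundary by renormalizing the blocks, and we replace $X$ by $Xe^\eta$.
\end{proof}

\section{A vanishing theorem}

Let $\mathcal A_\alpha$ be the sheaf of endomorphisms of $\mathcal M_\alpha$, with the following convention at a pole. At every point of the closed disc $B$, the stalk of $\mathcal A_\alpha$ is the ring $\operatorname{Mat}_{d-1}(R)\oplus R$ of matrices which do not mix the finite sheets with the infinite one. In other words, the mixing entries are extended by zero from $U\setminus B$.

Let $0<\delta\le c_0$ and $N\in\R$. The quotient sheaves
\[ \{b\in\mathcal A_\alpha;\ \deg_z b<-N\}\big/\{b\in\mathcal A_\alpha;\ \deg_zb<-N-\delta\} \]
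are glued by conjugation with $g^0$ into a sheaf $\mathcal G_N$ on $M$. Indeed, matrices which are $\equiv_{c_0}1$ act trivially on them. Similarly, set
\[ R_N=\{r\in R;\ \deg r<-N\}/\{r\in R;\ \deg r<-N-\delta\}. \]

At each turning point, let $Y$ be the closed tripod formed by the three Stokes rays inside $B$. Define a subsheaf $\mathcal D_N\subset\mathcal G_N$ as follows. Outside the tripods, it consists of the classes of diagonal matrices. Between $\ell_n$ and $\ell_{n+1}$ this refers to the frame $(y_n,y_{n+1})$; on $\ell_n\setminus Y$ the two frames give the same classes. On $Y$, it consists of the diagonal matrices which are scalar on the Airy block.

Thus $\mathcal D_N$ is the direct image of the constant sheaf $R_N$ on the space obtained from $\Sb$ by identifying the two colliding sheets above each $Y$. This identification replaces a star with six legs by a star with three legs, so it is a homotopy equivalence. Therefore $H^q(M,\mathcal D_N)=H^q(\Sb,R_N)$.

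\begin{thm}\label{thm:vanish}
If $\D$ and $\delta$ are small enough, then for both rings $R$ and for every $N$, all cohomology groups of $\mathcal G_N/\mathcal D_N$ vanish. Consequently:
\begin{enumerate}
\item every class in $H^1(M,\mathcal G_N)$ is represented by $D(\eta)$ for some homomorphism $\eta:H_1(\Sb,\Z)\to R_N$;
\item the trace induces an isomorphism $H^2(M,\mathcal G_N)\to H^2(M,R_N)$.
\end{enumerate}
\end{thm}

We call a sheaf \emph{acyclic} if all its cohomology groups vanish, including $H^0$. By proper base change \cite[section 2.5]{KS}, a sheaf on a compact space is acyclic as soon as it is acyclic on every fibre of some continuous map to a Hausdorff space. Our fibres will be intervals and tripods. A subsheaf $\mathcal F$ of a constant sheaf on $[0,1]$ is called \emph{increasing} if $\mathcal F_s\subset\mathcal F_t$ for $s\le t$.

\begin{lm}\label{lm:interval}
If $\mathcal F'\subset\mathcal F$ are increasing and have the same stalk at $0$, then $\mathcal F/\mathcal F'$ is acyclic.
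\end{lm}

\begin{proof}
Cover $[0,1]$ by small intervals $J_1,\dots,J_m$, ordered from left to right, such that only consecutive ones meet. A section of $\mathcal F$ on $J_j\cap J_{j+1}$ extends to $J_{j+1}$, so every $1$-cocycle is a coboundary. Hence the only cohomology of $\mathcal F$ is $H^0=\mathcal F_0$. The same holds for $\mathcal F'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanish}]
The two consequences follow from $H^q(M,\mathcal G_N)=H^q(\Sb,R_N)$. For the second one, note that the trace induces the transfer map of $\pi$, which is an isomorphism in degree $2$ because $\Sb$ is connected.

\emph{Step 1: localization.} Choose a smooth partition of unity $\chi_1,\dots,\chi_m$ on $M$. For each turning point, one of these functions is compactly supported in $U$ and equals $1$ near $B$. The others have very small supports. Set
\[ w_j=-N-\delta+\delta(\chi_1+\dots+\chi_j), \]
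and let $\mathcal Q_j$ be the image of $\{b;\ \deg_zb<w_j(z)\}$ in $\mathcal G_N/\mathcal D_N$. These sheaves increase from $0$ to $\mathcal G_N/\mathcal D_N$. So it suffices to prove that each $\mathcal Q_j/\mathcal Q_{j-1}$ is acyclic.

This quotient is supported in $\operatorname{supp}\chi_j$. If this support is small, the quotient is the direct sum of the contributions of the off-diagonal entries in a frame. At a turning point, it is the direct sum of the contributions of the morphisms between distinct blocks, and of the endomorphisms of the Airy block.

\emph{Step 2: off-diagonal summands.} For each of these, we place $\operatorname{supp}\chi_j$ in the interior of a compact set fibred by arcs, along which the relevant differences of weights have derivative at most $-c$, uniformly for $E\in\D$.

For a small support, this is possible because $\Re(S_i-S_{i'})$ has no critical point. Near the disc $B$ of a pole, and for the mixing entries, we use arcs of circles, thanks to (M1). Each such arc is either disjoint from $B$ or contained in $B$, and in the latter case the summand vanishes on it. At a turning point we use parallel chords, thanks to (M2).

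We have $dw_j=O(\delta)$, independently of $N$. So for small $\delta$ and for every fixed $b$ in the summand, the functions $\deg_zb-w_j(z)$ and $\deg_zb-w_{j-1}(z)$ are non-increasing along the arcs. On each arc, the summand is thus a quotient of two increasing sheaves. They agree at the initial point, where $w_j=w_{j-1}$, and Lemma \ref{lm:interval} applies.

\emph{Step 3: the Airy block.} Let $\mathcal Q$ be the remaining summand. Take a closed round disc in $U$ containing $\operatorname{supp}\chi_j$ in its interior. The Stokes rays divide it into three sectors. Map it to a tripod by using the function $|\Im\zeta^{3/2}|$ on each sector, with one leg for each sector.

All fibres but one are arcs (or points) inside an open sector. On such an arc, $\mathcal Q$ consists of two off-diagonal entries, whose differences of weights are $\pm\frac43\Re\zeta^{3/2}$. These functions are monotone along the arc, with derivative bounded away from zero outside $B$, while $w_{j-1}$ and $w_j$ are constant near $B$. So the argument of step 2 applies.

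The last fibre is the union of the three closed rays. On $\ell_n$ we use the frame $(y_n,y_{n+1})$ and set $\rho=\frac43|\zeta|^{3/2}$. An entry $r$ sending $y_n$ to $y_{n+1}$ has degree $\deg r+\rho$. Let $\mathcal L_n$ be the quotient sheaf defined by this entry on the closed ray $\overline\ell_n$. Orienting the ray towards the turning point, Lemma \ref{lm:interval} shows that $\mathcal L_n$ is acyclic.

Taking these three entries defines a morphism
\[ \mathcal Q\longrightarrow\mathcal L_0\oplus\mathcal L_1\oplus\mathcal L_2,\qquad b\longmapsto\big(\det(y_n,by_n)\big)_n \]
on our fibre. In the basis $(y_0,y_1)$ it reads
\[ \begin{pmatrix}b_{00}&b_{01}\\ b_{10}&b_{11}\end{pmatrix}\longmapsto\big(b_{10},\,-b_{01},\,b_{10}-b_{01}+b_{11}-b_{00}\big). \]
At the turning point, the stalk of $\mathcal Q$ consists of the matrices over $R_N$ modulo scalars, so the morphism is an isomorphism there. It is onto at all other points.

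Its kernel is therefore a sum of sheaves on the three rays, each extended by zero at the turning point. On $\ell_n$ there are two summands. The first is given by the entry sending $y_{n+1}$ to $y_n$, of degree $\deg r-\rho$. Orienting the ray outwards, it is a quotient of two increasing sheaves whose initial stalks are both zero. The second is the diagonal modulo scalars. By the definition of $\mathcal D_N$, it is supported on the segment $\overline\ell_n\cap B$, where it is constant except for its zero stalk at the turning point. Both are acyclic by Lemma \ref{lm:interval}. Hence $\mathcal Q$ is acyclic on the last fibre too.
\end{proof}

\section{Global normal form}

We now fix $\D$ and $\delta$. Choose a point $z_*$ in an ordinary disc, and arcs from $z_*$ to the poles which meet only at $z_*$. We take the $i$-th arc to enter the disc $B$ of $o_i$ at a single point $o'_i$, and to avoid the other discs $B$.

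\begin{thm}\label{thm:WKB}
There is a constant $C$ such that, for every $N>0$, there exist a system of Voros symbols $X$, bases of solutions of $Ps=0$ near $z_*$ and near each $o_i'$, and matrices $K_i,K_i'$ over $\Z[H]$, independent of $E$ and $k$, with the following properties.
\begin{enumerate}
\item The bases are holomorphic in $E\in\D$. Their Wronskian matrices, and the inverses of these, are $O(e^{Ck})$. At $o'_i$, the first $d-1$ solutions extend holomorphically to $o_i$, and the last one has monodromy $X_{\gamma_i}$.
\item The connection matrix along the $i$-th arc is $K_i(X)+O(e^{-Nk})$, and its inverse is $K_i'(X)+O(e^{-Nk})$, uniformly on $\D$.
\item Every $\gamma$ which occurs in $K_i$ or $K_i'$ satisfies $\Re Z_\gamma\le C$ on $\D$.
\end{enumerate}
\end{thm}

We will refine the cover finitely many times. Each set of a refinement inherits the model of a disc containing it, and $g^0$ is the identity between two sets coming from the same disc. Between such sets, we only allow morphisms belonging to $\mathcal A_\alpha$. Since $M$ is compact, \v Cech cohomology agrees with sheaf cohomology, and cochains with values in a quotient sheaf can be lifted after refinement. We abbreviate $g_{\alpha_0\alpha_1}$ to $g_{01}$.

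\begin{lm}\label{lm:exist}
For every $N$, there is a cochain $g\equiv_{c_0}g^0$ over $\Z[H]$, on some finite refinement, such that $g_{01}g_{12}\equiv_Ng_{02}$.
\end{lm}

\begin{proof}
For $N=c_0$, take $g=g^0$. Suppose that $g$ works for some $N\ge c_0$. By associativity,
\[ e_{012}=(g_{01}g_{12}-g_{02})(g^0_{02})^{-1} \]
defines a $2$-cocycle with values in $\mathcal G_N$. We claim that its class vanishes.

Let $V_N$ be the set $\{1+r;\ \deg r<-c_0\}$ modulo elements of degree $<-N$. It is an abelian group, inverses being given by truncated geometric series, and there is an exact sequence
\[ 0\to R_N\to V_{N+\delta}\to V_N\to0 . \]
Since $\det g^0$ is an exact cocycle, $\det g/\det g^0$ is a cocycle with values in $V_N$. Its image under the connecting homomorphism is the class of $\operatorname{tr}e$. But $H^1(M,V_N)=0$, as $M$ is a sphere. So the class of $\operatorname{tr} e$ vanishes, and the claim follows from Theorem \ref{thm:vanish}.

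After refinement, $e$ is the coboundary of the class of a cochain $b$ of degree $<-N$. Then $(1-b)g$ works for $N+\delta$.
\end{proof}

\begin{lm}\label{lm:compare}
Let $g$ be given by Lemma \ref{lm:exist} for $N\in c_0+\delta\Z_{\ge0}$. After refinement, there are a system of Voros symbols $X$ and sections $u_\alpha\equiv_{c_0}1$ of $\mathcal A_\alpha$ over $\K$ such that $u_0G_{01}u_1^{-1}\equiv_Ng_{01}(X)$.
\end{lm}

\begin{proof}
Over $\K$, a matrix $u\equiv_{c_0}1$ is invertible and $u^{-1}\equiv_{c_0}1$. By Lemma \ref{lm:first}, we have $G\equiv_{N'}g(X)$ for $N'=c_0$. Suppose that this holds, after a change of bases, for some $N'$ with $c_0\le N'\le N-\delta$. Both $G$ and $g(X)$ are cocycles modulo $\equiv_{N'+\delta}$, so
\[ \big(G_{01}-g_{01}(X)\big)g^0_{01}(X)^{-1} \]
defines a $1$-cocycle with values in $\mathcal G_{N'}$. By Theorem \ref{thm:vanish}, it is cohomologous to some $D(\eta)$. Lift $\eta$ to a homomorphism $H_1(\Sb,\Z)\to\K$ with values of degree $<-N'$, and set $X'=Xe^\eta$. This is again a system of Voros symbols. It has the same values on the $\gamma_i$, so the models are unchanged.

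Passing from $X$ to $X'$ multiplies each monomial by $1+r$, with $\deg r<-N'$. Since $g-g^0$ has degree $<-c_0\le-\delta$, we obtain
\[ g(X')-g(X)\equiv_{N'+\delta}g^0(X')-g^0(X)\equiv_{N'+\delta}D(\eta)g^0(X). \]
So with $X'$ in place of $X$, our cocycle is a coboundary. After refinement, we remove it by a change of bases $u_\alpha\equiv_{N'}1$. This gives $G\equiv_{N'+\delta}g(X')$, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:WKB}]
Apply both lemmas at a level $N_1$, and use the bases modified by the $u_\alpha$. These matrices and their inverses have degree at most $0$. At $o_i'\in B$, they do not mix the finite sheets with the infinite one. This gives the first item, with $C$ independent of $N_1$.

The connection matrix along an arc is a product of transition matrices. Let $K_i$ be the corresponding product of the $g_{\alpha\beta}$. To estimate such a product, we define its degree using the weights at the two ends of the arc. Each transition matrix has degree at most $0$ at the point where it is used. Moving along the arc inside one open set increases the degree by at most a constant times the length travelled.

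Hence the entries of $K_i$ have degree at most $C$, whatever the number of factors. Replacing the factors one at a time shows that the entries of the connection matrix differ from those of $K_i(X)$ by elements of degree at most $C-N_1$. We take $N_1>N+C$, and we obtain $K_i'$ by reversing the arc.
\end{proof}

\section{Bohr-Sommerfeld conditions}

\subsection{Statement of the results}

\begin{thm}\label{thm:det}
Assume \textup{(H1)} and \textup{(H3)}, and let $E_0$ be regular. There exist a non-zero $Q\in\Z[\Lambda_{E_0}]$, a system of Voros symbols $X$ and a constant $c>0$ such that, on a fixed neighbourhood of $E_0$,
\[ \det(T_k(f)-E)=v_k(E)\big(Q(X)+O(e^{-ck})\big), \]
where $v_k$ is holomorphic and nowhere zero.
\end{thm}

\begin{thm}\label{thm:main}
Assume \textup{(H1)}, \textup{(H2)} and \textup{(H3)}. Then $\mu_k$ converges weakly to a probability measure $\mu$, and items 2 and 3 of the first theorem of the introduction hold.
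\end{thm}

\subsection{The determinant and the monodromy}

We use the bases of Theorem \ref{thm:WKB}, and identify the space of solutions at $z_*$ with $\C^d$. Continuing the basis at $o_i'$ back to $z_*$, let $e_i\in\C^d$ be its last vector and $l_i$ the last element of its dual basis. The monodromy around $o_i$ is
\[ \mathsf M_i=1+(X_{\gamma_i}-1)\,e_i\otimes l_i . \]
Order the arcs so that $\mathsf M_1\cdots\mathsf M_{2d}=1$, and consider the complex
\begin{equation}\label{eq:complex}
\C^d\xrightarrow{\ \mathsf A\ }\C^{2d}\xrightarrow{\ \mathsf B\ }\C^d ,
\end{equation}
where
\[ \mathsf Av=(l_i(v))_i,\qquad\mathsf Bt=\sum_it_i(X_{\gamma_i}-1)\mathsf M_1\cdots\mathsf M_{i-1}e_i . \]
For a set $I$ of $d$ indices, let $\mathsf A_I$ be the minor of $\mathsf A$ with rows in $I$, and $\mathsf B_I$ the minor of $\mathsf B$ with columns outside $I$.

\begin{lm}\label{lm:torsion}
There is a holomorphic function $\tau_k$ on $\D$, with the same zeros and multiplicities as $\det(T_k(f)-E)$, such that $\mathsf A_I=\pm\tau_k\mathsf B_I$ for all $I$.
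\end{lm}

\begin{proof}
We work over the ring $\mathcal O$ of germs of holomorphic functions of $E$ at a point of $\D$. The operator $P$ is onto on germs of holomorphic sections of $L^k$ depending on $E$, including at the poles (see step 3 of the appendix). Let $\mathcal S$ be its kernel. Since $L^k$ has no higher cohomology,
\[ H^1(M,\mathcal S)=\operatorname{coker}\big(T_k(f)-E\ \text{on}\ \Hil_k\otimes\mathcal O\big),\qquad H^2(M,\mathcal S)=0 . \]

The sheaf $\mathcal S$ is locally constant outside the poles, and its stalk at $o_i$ is $\ker l_i$. Our arcs form a tree whose complement is a cell. The corresponding cellular complex of $\mathcal S$ is
\[ \mathcal O^d\oplus\bigoplus_i\ker l_i\longrightarrow(\mathcal O^d)^{2d}\longrightarrow\mathcal O^d . \]
Cancelling the summands $\ker l_i$ leaves \eqref{eq:complex}, tensored with $\mathcal O$.

Therefore $\mathsf B$ is onto, and $\ker\mathsf B$ is a bundle of rank $d$ with Pl\"ucker coordinates $\pm\mathsf B_I$. Let $\tau_k$ be the determinant of $\mathsf A:\mathcal O^d\to\ker\mathsf B$ with respect to these coordinates. Its order of vanishing is the length of $H^1(M,\mathcal S)$, and so is that of $\det(T_k(f)-E)$.
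\end{proof}

The next lemma bounds the exponential accuracy that we need. Let $\frac12\D$ be the concentric disc of half radius.

\begin{lm}\label{lm:lower}
There is a constant $C$, independent of $N$, such that for all large $k$ there are $I$ and $E\in\frac12\D$ with $|\mathsf A_I(E)|\ge e^{-Ck}$ and $|\mathsf B_I(E)|\ge e^{-Ck}$.
\end{lm}

\begin{proof}
The characteristic polynomial is monic, so $|\det(T_k(f)-E)|\ge e^{-Ck}$ for some $E\in\frac12\D$. Since $\|T_k(f)\|\le\sup|f|$, we have $\|(T_k(f)-E)^{-1}\|\le e^{Ck}$ at this point.

Let $v$ be a unit vector and $\varepsilon=\|\mathsf Av\|$. Continue the solution $v$ along a fixed path to each disc $U_\alpha$ of section \ref{sect:models}. In the disc of $o_i$, subtract $l_i(v)e_i$. This gives holomorphic solutions $s_\alpha$. They differ by $O(\varepsilon e^{Ck})$ on the overlaps, because continuation along a fixed path avoiding the poles is $O(e^{Ck})$.

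Glue the $s_\alpha$ by a partition of unity and apply $\Pi_k$. By H\"ormander's $\bar\partial$-estimate, we get $s\in\Hil_k$ with $\|s-s_\alpha\|_{L^2(U_\alpha)}=O(\varepsilon e^{Ck})$. Cauchy's inequalities give $\|Ps\|=O(\varepsilon e^{Ck})$, hence $\|s\|=O(\varepsilon e^{Ck})$. But the solution near $z_*$ has norm at least $e^{-Ck}$. Thus $\varepsilon\ge e^{-Ck}$, and some minor satisfies $|\mathsf A_I|\ge e^{-Ck}$.

Now let $l$ be a unit covector and $\varepsilon=\|l\mathsf B\|$. By (H1), $|X_{\gamma_i}-1|\ge\frac12$, so $l(e_i)=O(\varepsilon e^{Ck})$ by induction on $i$. Lagrange's bilinear concomitant identifies covectors with solutions of the transposed equation, which are sections of $T^*M\otimes L^{-k}$. The transposed operator also satisfies (H1), with residues $-\varrho_i$. So the covector $l-l(e_i)l_i$, being invariant under $\mathsf M_i$, gives a solution holomorphic at $o_i$. We repeat the gluing argument. This time the bundle has negative degree, and the Bochner-Kodaira inequality shows directly that the local solutions are $O(\varepsilon e^{Ck})$. Hence $\varepsilon\ge e^{-Ck}$, and some minor satisfies $|\mathsf B_J|\ge e^{-Ck}$.

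Finally, $|\tau_k|=|\mathsf A_J/\mathsf B_J|\le e^{Ck}$, so $|\mathsf B_I|=|\mathsf A_I/\tau_k|\ge e^{-Ck}$.
\end{proof}

We also need Ritt's theorem \cite{Ritt}: if the quotient of two finite exponential sums $\sum c_je^{\lambda_js}$, with complex constants $c_j$ and $\lambda_j$, is entire, then it is itself such a sum.

\begin{proof}[Proof of Theorem \ref{thm:det}]
Write $\Lambda=\Lambda_{E_0}$. By Theorem \ref{thm:WKB}, every minor of $\mathsf A$ and $\mathsf B$ is of the form $r(X)+O(e^{(C-N)k})$, with $r\in\Z[H]$ and $\deg r\le C$. Here $C$ is independent of $N$, and we may take the same $C$ in Lemma \ref{lm:lower}. Fix $N>6C$, and a set $I$ which occurs in that lemma for infinitely many $k$.

For each of the two minors $\mathsf A_I$ and $\mathsf B_I$, some $\gamma$ occurring in $r$ satisfies $\sup_{\frac12\D}\Re Z_\gamma\ge-C$. Harnack's inequality for the non-negative function $C-\Re Z_\gamma$ gives $\Re Z_\gamma(E_0)\ge-5C>C-N$. So near $E_0$, the terms of $r$ with maximal $\Re Z_\gamma(E_0)$ are exponentially larger than the other terms and than the remainder. They lie in one coset of $\Lambda$. Hence there are non-zero $Q_1,Q_2\in\Z[\Lambda]$ such that
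\begin{equation}\label{eq:ratio}
t_k\cdot\big(Q_2(X)+O(e^{-ck})\big)=Q_1(X)+O(e^{-ck})
\end{equation}
near $E_0$, where $t_k$ is the product of $\pm\tau_k$ and a Voros symbol.

We claim that $Q_2$ divides $Q_1$ in $\Q[\Lambda]$. Set $E=E_0+s/k$. Along a subsequence,
\[ X_\gamma\to\chi(\gamma)\exp(sZ_\gamma'(E_0)),\qquad\gamma\in\Lambda, \]
locally uniformly in $s$, for some character $\chi:\Lambda\to\C^\times$. By (H3), the map $\gamma\mapsto Z'_\gamma(E_0)$ is injective on $\Lambda$. So $Q_1(X)$ and $Q_2(X)$ converge to non-zero exponential sums. Their quotient is entire by \eqref{eq:ratio} and Hurwitz's theorem, and Ritt's theorem shows that it is an exponential sum. Keeping only its frequencies of the form $Z'_\gamma(E_0)$, $\gamma\in\Lambda$, we find $Q\in\C[\Lambda]$ with $Q_1=QQ_2$. The coefficients of $Q$ are the unique solution of a rational linear system, so they are rational.

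Let $q_k$ be the factor multiplying $t_k$ in \eqref{eq:ratio}. Shrinking $c$ and the neighbourhood, we have $(t_k-Q(X))q_k=O(e^{-ck})$. The subharmonic functions $k^{-1}\log|q_k|$ are bounded above. Outside finitely many curves, they converge to the maximum of the $\Re Z_\gamma$ occurring in $Q_2$, so they converge to it in $L^1_{\rm loc}$. This limit is continuous and vanishes at $E_0$. The sub-mean value inequality for $\log|t_k-Q(X)|$, on discs of a fixed small radius, now gives $t_k=Q(X)+O(e^{-ck/2})$ near $E_0$. We clear the denominators of $Q$ and apply Lemma \ref{lm:torsion}.
\end{proof}

\subsection{The limit distribution}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $E_0\notin\Exc$, write $Q=\sum n_\gamma[\gamma]$, and set
\[ u=\max_{n_\gamma\ne0}\Re Z_\gamma . \]
Restrict to a neighbourhood of $E_0$ where these functions are smaller than $c/2$ in modulus. As above, $k^{-1}\log|Q(X)+O(e^{-ck})|\to u$ in $L^1_{\rm loc}$. So $\mu_k\to\frac1{2\pi}\Delta u$ near $E_0$.

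By (H3), the functions $\Re Z_\gamma$, for $\gamma$ in a basis of $\Lambda_{E_0}$, are part of a real analytic coordinate system. In these coordinates, $u$ is the support function of the Newton polygon of $Q$. The support of $\Delta u$ is therefore empty if this polygon is a point, a smooth arc if it is a segment, and a finite union of arcs issuing from $E_0$ otherwise. At distance at least $C/k$ from this set, one monomial dominates the sum of the others and the remainder, so there is no eigenvalue.

If the polygon is a segment, we absorb a monomial into $v_k$ and view $Q$ as a polynomial of degree $n$ in one variable $X_\gamma$, with $\gamma$ primitive and $Q(0)\ne0$. Then $u=n\max(0,\Re Z_\gamma)$, which gives the density. Since $Z_\gamma'(E_0)\ne0$, the function $k^{-1}\log X_\gamma$ is a holomorphic coordinate on a fixed neighbourhood of $E_0$. Outside discs of radius $e^{-c'k}$ around the zeros of $Q(X_\gamma)$, with $c'$ small, $|Q(X_\gamma)|$ exceeds the remainder. Rouch\'e's theorem gives \eqref{eq:BS}.

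It remains to prove convergence on all of $\C$. The supports of the $\mu_k$ are uniformly bounded, and any two limit points agree outside the finite set $\Exc$. They also have the same holomorphic moments, because $(k+1)^{-1}\operatorname{tr}T_k(f)^j$ converges to the mean of $f^j$ on $M$ \cite{BMS}. A finitely supported measure whose holomorphic moments all vanish is zero. So the limit point is unique.
\end{proof}

\begin{prop}\label{prop:atoms}
For almost every $f\in\Pol_d$, the measure $\mu$ has no atoms.
\end{prop}

\begin{proof}
The functions $\Phi_k(g)=(k+1)^{-1}\log|\det T_k(g)|$ are plurisubharmonic on $\Pol_d$. They satisfy $\Phi_k(g)\le\log\sup|g|$, and $\Phi_k(g)\ge\log\min g$ if $g>0$ on $M$. So a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function $\Phi$, which is finite at every positive $g$. By Fubini's theorem, for almost every $f$,
\[ \mu=\frac1{2\pi}\Delta_E\Phi(f-E). \]
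An atom at $E$ therefore requires both $E\in\Exc$ and $\Phi(f-E)=-\infty$.

Each manifold $I_j$ of section \ref{sect:generic} contains a point with positive symbol. To see this, take $z=0$ and a binary form $q(w)$ of degree $d$, with $q(0)\neq0$, vanishing on the required divisor (on $2[w]$ for $I_1$). If $\bar q$ has the conjugate coefficients, then
\[ F(z,w)=\bar q(z)q(w)+z^2w^2(1+zw)^{d-2} \]
is suitable. Since $I_j$ is connected, the pull-back of $\Phi$ to $I_j$ is finite outside a null set $I_j'$. The map $I_j\times\C\to\Pol_d$ which adds the constant $E$ to the symbol is smooth, between manifolds of equal dimension. So the image of $I_j'\times\C$ is a null set. Almost every $f$ avoids these images, and then $\mu$ has no atom.
\end{proof}

\section{An example in degree two}

When $d=2$, our assumptions can be checked by hand. Under (H1), the set $\Exc$ consists of the critical values of $f$ on the complex quadric, so (H2) holds.

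The curve $\Sb_E$ has genus one, and $dz/\partial_\xi p$ is a non-zero holomorphic form on it. Its periods along independent classes of $H_1(\Sb_E,\Z)$ are independent over $\R$. So (H3) holds exactly when $\Lambda_E$ injects into $H_1(\Sb_E,\Z)$. Since $\Re Z_{\gamma_i}=-2\pi\Im\varrho_i$, this means that the only integer relations between the $\Im\varrho_i$ are the multiples of $\sum\Im\varrho_i=0$.

Consider the Lipkin-Meshkov-Glick symbol in a complex field,
\[ f=x_1^2-x_2^2+b_1x_1+b_2x_2+b_3x_3,\qquad b\in\C^3 . \]
We have $x_1+ix_2=2z(1-z\xi)$, $x_1-ix_2=2\xi$ and $x_3=1-2z\xi$. Hence $a_2(z,0)=2(1+z^4)$, and the four residues are
\[ \varrho=\frac12+\frac{\epsilon_1b_1+\epsilon_2b_2}{4\sqrt2}+\frac{i\epsilon_1\epsilon_2b_3}4,\qquad\epsilon_1,\epsilon_2=\pm1 . \]
So Theorem \ref{thm:main} applies as soon as $\Im b_1$, $\Im b_2$ and $\sqrt2\,\Re b_3$ are linearly independent over $\Q$, for instance for $b=(i,i\sqrt3,1)$. On each edge of $\Gamma$, the limit density of eigenvalues is an integer multiple of
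\[ \frac1{2\pi}\left|\oint_\gamma\frac{dz}{\sqrt{a_1^2-4a_2(a_0-E)}}\right| , \]
where $a_j=a_j(z,0)$. This is a complete elliptic integral of the first kind.

\appendix
\section{Appendix: proof of Proposition \ref{prop:local}}

The method is classical (see for instance \cite{Sj}). We construct solutions with exponentially small errors, then correct them on a smaller disc. We take $o=0$ and normalize the holomorphic phases to vanish at $(0,E_0)$. All operations below are holomorphic in $E$.

\paragraph{Step 1: simple roots.}
Let $\partial_zS$ be a finite simple root of $p=E$. Then $e^{-kS}Pe^{kS}=\sum c_j(z,h)(h\partial_z)^j$, with $c_0=O(h)$ and $c_1(0,0)\ne0$. Divide by $hc_1(z,0)$ and conjugate by a solution of the first transport equation. The operator becomes
\begin{equation}\label{eq:transport} \partial_z+\sum_{r\ge1}h^rD_r , \end{equation}
where $D_r$ has order at most $\min(r+1,d)$ and coefficients bounded by $C^r$ near a disc $|z|\le\rho$.

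Let $\partial^{-1}$ be the primitive vanishing at $0$. The formal solution $\sum h^\ell b_\ell$ with $b_0=1$ and $b_\ell(0)=0$ for $\ell\geq1$ is given by
\[ b_\ell=\sum_{r_1+\dots+r_m=\ell}(-\partial^{-1}D_{r_1})\cdots(-\partial^{-1}D_{r_m})1 . \]
Move the derivatives in $D_r$ to the left and use Cauchy's inequalities. This shows that $\partial^{-1}D_r$ has norm at most $C^r\varepsilon^{-r}$ when the radius decreases by $\varepsilon$ within $[\rho/2,\rho]$. Taking $\varepsilon=\rho/(2\ell)$ gives $|b_\ell|\le(C\ell)^\ell$ for $|z|\le\rho/2$. Truncating the series at $\ell\le\varepsilon_0k$, with $\varepsilon_0$ small, gives an amplitude $b$ such that $P(e^{kS}b)=e^{kS}O(e^{-ck})$.

At a pole, $z^{d-1}P$ is a polynomial in $hz\partial_z$ with holomorphic coefficients. Its principal symbol has a simple root $z\xi=\varrho+z\partial_zS$, with $S$ holomorphic. Conjugating by $z^\nu e^{kS}$ gives $\sum c_j(z,h)(hz\partial_z)^j$, with $c_0=O(h)$ and $c_1(0,0)\ne0$. Moreover $c_0(0,h)=0$, because $\nu$ is an exponent. After division by $z$, we are again led to \eqref{eq:transport}. We obtain
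\begin{equation}\label{eq:floquet} P(z^\nu e^{kS}b)=z^{\nu-d+2}e^{kS}O(e^{-ck}), \end{equation}
where the last factor is holomorphic.

\paragraph{Step 2: turning points.}
At a ramification point $(0,\xi_0)$, we have $\partial_zp\ne0$ and $\partial^2_\xi p\ne0$. The curve is locally a graph $z=\partial_\xi\Psi(\xi,E)$. The Laplace transform $\sum a_j(-h\partial_\xi,h)\xi^j-E$ of $P$ is a differential operator, and this graph is a simple root of its symbol. The first part of step 1 provides an approximate solution $e^{-k\Psi}b(\xi,E,k)$.

At $(z,E)=(0,E_0)$, the phase $z\xi-\Psi$ has a cubic critical point at $\xi_0$. Choose three short segments from $\xi_0$ in the directions of steepest descent. Integrating along differences of consecutive segments, we get three functions
\[ \tilde y_n=k^{1/2}\int e^{k(z\xi-\Psi)}b\,d\xi , \]
whose sum is zero. The integrand is exponentially small at the endpoints. So integration by parts gives $P\tilde y_n=O(e^{-ck})$ for $(z,E)$ near $(0,E_0)$.

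By the Chester-Friedman-Ursell lemma \cite{CFU}, a holomorphic change of variable $\xi\mapsto t$ reduces the phase to $S^0(z,E)+t^3/3-\zeta(z,E)t$, where $\zeta$ is a local coordinate. The contours join the valleys of the Airy integral. With a suitable numbering, the method of steepest descent gives the stated expansion of $\tilde y_n$ for small $\zeta\ne0$ with $|\arg(\vartheta^n\zeta)|<\pi$.

\paragraph{Step 3: correction.}
Let $r$ be holomorphic on a small disc $|z|\le\rho$, with supremum $\|r\|$. In terms of $\mathbf s=((h\partial_z)^js)_{0\le j<d}$, the equation $Ps=r$ reads
\[ z\partial_z\mathbf s=kA(z,h)\mathbf s+k\,\frac{zr}{a_d}\,\mathbf e , \]
where $A$ is holomorphic and bounded, and $\mathbf e$ is the last basis vector.

If $0$ is not a pole, then $A(0,h)=0$. If it is a pole, $kA(0,h)$ has rank one, with image $\C\mathbf e$ and eigenvalue $\nu'=\nu-d+1$, and its spectral projectors are bounded. By (H1), $|n\pm\nu'|\ge cn$ for $n\geq 1$. In both cases, $\|(n-kA(0,h))^{-1}\|\le C/n$.

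We solve by a power series $\sum\mathbf s_nz^n$, taking $\mathbf s_0\in\C\mathbf e$ at a pole and $\mathbf s_0=0$ otherwise. Then
\[ |\mathbf s_0|\le C\|r\|,\qquad n|\mathbf s_n|\le Ck\Big(\rho^{-n}\|r\|+\sum_{j=1}^n\rho^{-j}|\mathbf s_{n-j}|\Big). \]
By the method of majorants, $|\mathbf s(z)|\le C\|r\|(1-|z|/\rho)^{-Ck}$. The solution depends linearly on $r$. This also proves the surjectivity used in Lemma \ref{lm:torsion}.

For a right-hand side $z^{\nu'+1}r$, as in \eqref{eq:floquet}, we write $\mathbf s=z^{\nu'}\sum_{n\ge1}\mathbf s_nz^n$. Since $\|(n+\nu'-kA(0,h))^{-1}\|\le C/n$, the series obeys the same bound.

Now apply this to the errors of steps 1 and 2, for which $\|r\|=O(e^{-ck})$. On a smaller disc, and for $E$ closer to $E_0$, the corrections are exponentially small compared with the approximate solutions. Subtracting them gives exact solutions with the same expansions and the same monodromy. By linearity, the relation $y_0+y_1+y_2=0$ is preserved. \qed

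\end{document}
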